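# Finiteness of attractor points for some weight 3 motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** A motive of weight 3 with $h^{3,0}=1$ is a rank two attractor if $H^{3,0}\oplus H^{0,3}$ splits off motivically. We consider families satisfying local Torelli and having full symplectic monodromy. We prove that a curve with full monodromy, and with infinite local monodromy at each boundary point, contains only finitely many attractor points over $\overline{\mathbb Q}$. This applies to every Lefschetz pencil of quintic threefolds. On a base of any dimension, we prove that the attractor points with good reduction outside a given finite set of primes are finite in number outside a fixed proper closed subset. The degrees of the points are unrestricted. The proofs combine a new theorem on the ramification of attractor points with a recently established zero-free half-plane for Dedekind zeta functions.

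## 1. Introduction

A nonconstant family of elliptic curves has infinitely many fibers with complex multiplication, and their Sato-Tate groups are smaller than $\mathrm{SU}(2)$. In higher weight such fibers should be much rarer. Fité, Kedlaya and Sutherland [FKS16] listed 26 possible Sato-Tate groups for weight 3 motives with Hodge numbers $(1,1,1,1)$. They searched the Dwork pencil for groups other than $\mathrm{USp}(4)$ and found only the Fermat quintic. They also record a heuristic of de Jong, which predicts finitely many exceptions in this family and in many others.

That prediction is now a case of the Zilber-Pink conjecture for variations of Hodge structure. Baldi, Klingler and Ullmo [BKU24] control the exceptional subvarieties of positive dimension. Cadoret and Tamagawa [CT13] control the exceptional points of bounded degree on a curve. Neither result reaches isolated points of unbounded degree.

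The method of Pila and Zannier [PZ08] divides this remaining problem in two. The *counting problem* is to show that few exceptional points have small complexity. The *Galois orbit problem* is to show that a point of large complexity has many conjugates. For curves in Shimura varieties, the second problem is usually treated by combining a height bound with the isogeny estimates of Masser and Wüstholz; this has recently settled the cases of $\mathcal A_2$ [OAI26b] and $Y(1)^3$ [Pap26]. Height bounds are also known for certain degenerating families of higher weight [Urb23], but the Masser-Wüstholz estimates require abelian varieties.

In this paper we treat the Galois orbit problem for one class of exceptional points in weight 3, without bounding their heights. Let $k\subset\mathbb C$ be a number field, and let $S$ be a smooth, geometrically connected, quasi-projective variety over $k$ of dimension $n\ge1$. Let $f\colon X\to S$ be a smooth projective family of threefolds with $b_1=0$. Let $\Gamma$ be a finite group, possibly trivial, acting on $X$ over $S$. Put $\mathbb V=(R^3f_*\mathbb Q)^\Gamma$, and let $M_s$ be the corresponding motive at $s$. We assume the following throughout.

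* **(H1)** (Hodge numbers) The Hodge numbers of $\mathbb V$ are $(1,h,h,1)$.
* **(H2)** (Local Torelli) The Kodaira-Spencer map $T_sS\to\operatorname{Hom}(H^{3,0},H^{2,1})$ is injective for all $s\in S(\mathbb C)$.
* **(H3)** (Full monodromy) The monodromy group of $\mathbb V$ is Zariski dense in $\mathrm{Sp}_{2h+2}$.

Condition (H2) is automatic for an effectively parametrized family of Calabi-Yau threefolds.

Let $\epsilon_s$ be the operator acting by $1$ on $H^{3,0}\oplus H^{0,3}$ and by $-1$ on $H^{2,1}\oplus H^{1,2}$. We call $s\in S(\overline k)$ an *attractor point* if a positive multiple of $\epsilon_s$ is an endomorphism of $M_s$ over $\overline k$, in André's category of motives [And96]. Scale this endomorphism to be primitive on the integral lattice, and write it as
$$a_s=\sqrt{Q(s)}\,\epsilon_s,\qquad Q(s)\in\mathbb Z_{>0}.$$
When $Q(s)$ is a square, this is the motivic form of Moore's rank two attractors [Moo98, COES20]. Taking traces shows that $Q(s)$ is a square unless $h=1$. For $h=1$, the definition corresponds to 22 of the 26 groups of [FKS16] (Remark 2.2).

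**Theorem 1.1.** *Let $C$ be a smooth connected curve over $\overline k$, with completion $\overline C$, and let $C\to S$ be a morphism. Suppose that the pullback of $\mathbb V$ has full monodromy, and has infinite local monodromy at every point of $\overline C\setminus C$. Then only finitely many points of $C(\overline k)$ map to attractor points.*

No point of maximally unipotent monodromy is needed, and $C$ may be complete. For the base itself, we measure bad reduction by an integer $B(s)$. Up to a fixed factor, it is the product of the primes at which $s$ is not integral (§2.2).

**Theorem 1.2.** *There are a closed subset $Z\subsetneq S$ and a constant $c$ such that every attractor point $s\notin Z$ satisfies*
$$Q(s)\le c\,(\log B(s))^c.$$
*For every $\eta>0$, the number of attractor points $s\notin Z$ with $B(s)\le T$ is $O_\eta((\log T)^\eta)$. In particular, only finitely many attractor points outside $Z$ have good reduction away from a given finite set of primes.*

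This applies to the 101-dimensional moduli space of quintic threefolds (§6). The main new ingredient is an analogue of the fact that a ring class field ramifies only at primes dividing the discriminant of its order.

**Theorem 1.3.** *For every attractor point $s$, the field $K_s=k\bigl(s,\sqrt{Q(s)}\bigr)$ is unramified over $\mathbb Q$ at all primes not dividing $B(s)Q(s)$.*

We prove Theorem 1.3 in §3 using integral $p$-adic Hodge theory. The same method shows that, in the setting of Theorem 1.1, large primes of bad reduction divide $Q(s)$. In §4 we use these facts to find a Frobenius element of small norm whose characteristic polynomial bounds $Q(s)$. The counting problem is treated in §5 by standard methods.

Controlling ramification by $p$-adic periods goes back to Coleman's work on torsion points [Col87]; see [DP26] for Zilber-Pink on curves in abelian varieties, and [Fu26] for other $p$-adic aspects of attractors. Small Frobenius elements were used for the André-Oort conjecture, under GRH, by Edixhoven [Edi98].

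Our results have the following limits. They concern motivated splittings, so passing to arbitrary splittings of Hodge structures would require a case of the Hodge conjecture. They do not treat the groups $D$, $\mathrm U(2)$ and $N(\mathrm U(2))$ of [FKS16]. Finally, Theorems 1.1 and 1.2 use Theorem 4.1, which we quote from a recent preprint of Liu; it is also a consequence of GRH. Theorem 1.3 does not depend on it.

## 2. Attractor points

### 2.1. Galois conjugates

Write $V_{\mathbb Z}$ for the $\Gamma$-invariants of $H^3(X_s(\mathbb C),\mathbb Z)/\text{torsion}$, and put $V_\ell=V_{\mathbb Z}\otimes\mathbb Q_\ell$. Let $F^\bullet$ denote the Hodge filtration. Set $\epsilon_0=\epsilon_3=1$ and $\epsilon_1=\epsilon_2=-1$.

Motivated cycles are built from algebraic cycles and the Lefschetz involution. They are therefore Hodge classes, are stable under Galois conjugation, and are compatible with the Betti, de Rham, étale and $p$-adic comparison isomorphisms. These are the only properties we need.

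**Lemma 2.1.** *Let $s$ be an attractor point, and put $Q=Q(s)$ and $a=a_s$.*

*(a) Every conjugate of $s$ over $k$ is an attractor point with the same value of $Q$.*

*(b) The action of $a$ on $V_\ell$ commutes with $\operatorname{Gal}(\overline k/K_s)$.*

*(c) For every embedding $\overline k\to\mathbb C_\ell$, the endomorphism $a$ acts by $\epsilon_i\sqrt Q$ on the Hodge-Tate summand of $V_\ell\otimes\mathbb C_\ell$ corresponding to $\operatorname{gr}^i_F$.*

*Proof.* The de Rham realization of $a$ acts on $\operatorname{gr}^i_F$ by $\epsilon_i\sqrt Q$, which gives (c).

For $\sigma\in\operatorname{Gal}(\overline k/k)$, the endomorphism $\sigma(a)$ of $M_{\sigma(s)}$ acts on $\operatorname{gr}^i_F$ by $\epsilon_i\sigma(\sqrt Q)$. It respects the Hodge decomposition, so its Betti realization is $\sigma(\sqrt Q)\epsilon_{\sigma(s)}$. It is integral and primitive, because $\sigma$ identifies the $\ell$-adic lattices at $s$ and $\sigma(s)$ for every $\ell$. This proves (a) and (b). ∎

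**Remark 2.2.** Let $h=1$, and define the Sato-Tate group using André's motivic Galois group. Suppose that, over a large enough number field, this group lies in a conjugate of $\mathrm{SU}(2)\times\mathrm{SU}(2)$. Then it fixes a nonzero vector in the five-dimensional space of self-adjoint endomorphisms of trace zero, so $M_s$ has such an endomorphism. Being a real self-adjoint Hodge endomorphism of trace zero, it is a multiple of $\epsilon_s$. Thus $s$ is an attractor point. In [FKS16, Table 1], this corresponds to all groups except $D$, $\mathrm U(2)$, $N(\mathrm U(2))$ and $\mathrm{USp}(4)$. It includes all motives with complex multiplication.

### 2.2. Integral models

Choose an integer $B_0>0$ divisible by $6|\Gamma|$ and by the discriminant of $k$. By enlarging $B_0$, we may arrange the following.

* $S$ extends to a smooth scheme $\mathcal S$ over $\mathcal O_k[1/B_0]$, and $X$ extends to a smooth projective $\mathcal S$-scheme with an action of $\Gamma$.
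* The relative Hodge cohomology is locally free, and the Hodge-de Rham spectral sequence degenerates.
* The Kodaira-Spencer map of (H2) is injective at every point of $\mathcal S$.

Call a prime $p\nmid B_0$ *bad* for $s$ if $s$ fails to be an integral point of $\mathcal S$ at some place above $p$. We define $B(s)$ to be $B_0$ times the product of the bad primes for $s$.

## 3. Ramification

### 3.1. Horizontal endomorphisms

Fix a prime $p\ge5$ and put $W=W(\overline{\mathbb F}_p)$. Let $R=W[[x]]$, where $x$ is a tuple of variables. We consider a projective $R$-scheme $\mathcal X$ of one of two kinds:

(i) $\mathcal X$ is smooth over $R$;

(ii) $x$ is a single variable and $\mathcal X$ is semistable, with local equations $t_0\cdots t_r=x$.

In case (ii), de Rham and crystalline cohomology are logarithmic. We assume that the de Rham cohomology of $\mathcal X/R$ is free in every degree. Let $\mathcal H$ be its part of degree 3, with Gauss-Manin connection $\nabla$, and let $\mathcal H_0$ be its fiber at $x=0$. Let $N\in\operatorname{End}(\mathcal H_0)$ be the residue of $\nabla$. It is nilpotent, and it is zero in case (i).

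Let $\mathcal O$ be the ring of power series over $W[1/p]$ converging on the open unit polydisc. Dwork's trick ([Kat73, §3], [Ked10, Ch. 17]), applied to the crystalline Frobenius, gives an isomorphism
$$Y\colon\mathcal H_0\otimes_W\mathcal O\longrightarrow\mathcal H\otimes_R\mathcal O,\qquad Y(0)=1,$$
which carries $d+N\,dx/x$ to $\nabla$. The horizontal endomorphisms of $\mathcal H\otimes\mathcal O$ are the maps $Yu_0Y^{-1}$ with $u_0$ constant and $[N,u_0]=0$. Each is determined by its value at any one point.

By a *point* $y$ of the polydisc we mean a tuple in the maximal ideal of some complete valued field $L\supset W[1/p]$. We normalize valuations by $v(p)=1$. The valuation of a tuple or vector is the minimum over its coordinates. We put $\mathcal H_y=\mathcal H\otimes_{R,y}\mathcal O_L$.

Let $s\ne0$ be a point with coordinates in a finite extension $E$ of $W[1/p]$. Let $\Omega$ be the completed algebraic closure of $E$, and put $\Lambda=H^3_{\text{ét}}(\mathcal X_{s,\Omega},\mathbb Z_p)$. We use Fontaine's rings $A_{\inf}\subset A_{\rm cris}$ and the map $\theta\colon A_{\rm cris}\to\mathcal O_\Omega$. Choose compatible $p$-power roots $s^\flat$ of the coordinates of $s$. We regard $A_{\rm cris}$ as an $R$-algebra through $x\mapsto[s^\flat]$.

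Since $[p^\flat]$ has divided powers, a monomial of degree $j$ in $[s^\flat]$ is divisible by $\lfloor jv(s)\rfloor!$ in $A_{\rm cris}$. Hence every $g\in\mathcal O$ has a value $g([s^\flat])\in A_{\rm cris}[1/p]$. This value maps to $g(s)$ under $\theta$, and to $g(0)$ under the natural map $A_{\rm cris}\to W$.

We need two comparison theorems. They are due to Bhatt, Morrow and Scholze in case (i) [BMS18, Theorem 4.28 and §14], and to Česnavičius and Koshikawa in case (ii) [ČK19, §5 and Theorem 8.7]. They apply because the de Rham cohomology is free, and they allow arbitrary ramification in $E$.

* **(C1)** The module $\mathfrak M=H^3_{A_{\inf}}(\mathcal X_s)$ is the finite free Breuil-Kisin-Fargues module functorially attached to the de Rham Galois lattice $\Lambda$. In particular, a Galois-equivariant endomorphism $u$ of $\Lambda$ induces one of $\mathfrak M$, whose specialization along $\theta$ is $D_{\rm dR}(u)$.
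* **(C2)** There is a Galois-equivariant isomorphism $\mathfrak M\otimes A_{\rm cris}\simeq H^3_{\rm cris}(\mathcal X_{s,\mathcal O_\Omega/p}/A_{\rm cris})$, compatible with the specializations of both sides to de Rham cohomology.

**Proposition 3.1.** *Let $u$ be a Galois-equivariant endomorphism of $\Lambda$. There is an element $u_0\in\operatorname{End}(\mathcal H_0)$, commuting with $N$, such that $u(x)=Yu_0Y^{-1}$ satisfies*
$$u(s)=D_{\rm dR}(u),\qquad u([s^\flat])\in\operatorname{End}(\mathcal H)\otimes_RA_{\rm cris}.$$

*Proof.* The base change of $\mathcal X$ to $A_{\rm cris}$ lifts $\mathcal X_{s,\mathcal O_\Omega/p}$. So the crystalline cohomology in (C2) is $\mathcal H\otimes_RA_{\rm cris}$, and $u$ induces a Galois-equivariant endomorphism $\tilde u$ of this module.

An element $\sigma$ of the Galois group acts first on $A_{\rm cris}$, and then by parallel transport for $\nabla$ from $\sigma[s^\flat]$ to $[s^\flat]$. The values of horizontal sections are therefore invariant. Put $\lambda=0$ in case (i), and $\lambda=\log[s^\flat]\in B_{\rm st}$ in case (ii). Then $Y([s^\flat])e^{-\lambda N}$ takes a basis of $\mathcal H_0$ to an invariant basis of $\mathcal H\otimes_RB_{\rm st}$.

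The ring of invariants of $B_{\rm st}$ is $W[1/p]$. Hence, for some $u_0\in\operatorname{End}(\mathcal H_0)[1/p]$,
$$\tilde u=Y([s^\flat])\,e^{-\lambda N}u_0e^{\lambda N}\,Y([s^\flat])^{-1}.$$
In case (ii), $\lambda$ is transcendental over $B_{\rm cris}$, whereas $\tilde u$ and $Y([s^\flat])^{\pm1}$ have entries in $B_{\rm cris}$. This forces $[N,u_0]=0$. In both cases we obtain $\tilde u=u([s^\flat])$. Applying $\theta$ gives $u(s)=D_{\rm dR}(u)$, and applying $A_{\rm cris}\to W$ shows that $u_0$ is integral. ∎

Now suppose that $k\subset W[1/p]$, that $\mathcal X$ is a model of a pullback of $X$, and that $s$ maps to an attractor point with $p\nmid|\Gamma|Q$. Suppose also that the Hodge filtration on $\mathcal H$ has free graded pieces, and that the action of $\Gamma$ on de Rham cohomology extends to $\mathcal H$. Put $\mathcal V=\mathcal H^\Gamma$, and let $\omega$ generate $F^3\mathcal V$.

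**Lemma 3.2.** *There is an idempotent $e_0\in\operatorname{End}(\mathcal V_0)$, commuting with $N$, for which $e(x)=Ye_0Y^{-1}$ has the following properties.*

*(a) We have $e(s)\omega(s)=0$.*

*(b) Modulo $p$, the map $e_0$ preserves the Hodge filtration. It acts by $0$ on $\operatorname{gr}^3$ and $\operatorname{gr}^0$, and by $1$ on $\operatorname{gr}^2$ and $\operatorname{gr}^1$.*

*(c) For every real $\rho\ge v(s)$ there is a point $y$ with $v(y)=\rho$ and $e(y)\omega(y)\in p\mathcal V_y$.*

*Proof.* Since $p\nmid2Q$, we have $\sqrt Q\in W^\times$. By Lemma 2.1(b), we may apply Proposition 3.1 to the composite $u$ of $a$ with the projector onto the $\Gamma$-invariants. The map $u(x)$ commutes with $\Gamma$ and has square $Q$ on $\mathcal V$, since this holds at $s$. On $\mathcal V$, put
$$e(x)=\tfrac12\bigl(1-u(x)/\sqrt Q\bigr).$$

By Lemma 2.1(c), the filtered map $e(s)$ acts on the graded pieces as in (b). This gives (a). Both $e(s)$ and $e_0$ are images of the integral matrix $e([s^\flat])$. They have the same reduction in $\overline{\mathbb F}_p$, which gives (b).

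For (c), put $r=\rho/v(s)\ge1$. The Gauss valuation
$$w_r\Bigl(\sum_jp^j[c_j]\Bigr)=\inf_j\bigl(j+r\,v(c_j)\bigr)$$
is a valuation on $A_{\inf}$ [FF18, §1.4]. Let $L$ be the corresponding completed fraction field. The generator $\xi=[p^\flat]-p$ of $\ker\theta\cap A_{\inf}$ satisfies $w_r(\xi)\ge1$. Therefore
$$w_r(\xi^j/j!)\ge j-v(j!)\ge1\qquad(j\ge1).$$
So $A_{\inf}\to\mathcal O_L$ extends continuously to $A_{\rm cris}$, and the extension takes $\ker\theta$ into $p\mathcal O_L$.

Let $y$ be the image of $[s^\flat]$, so that $v(y)=\rho$. By (a), the coordinates of $e([s^\flat])\omega$ lie in $\ker\theta$. Their images are the coordinates of $e(y)\omega(y)$. ∎

Part (c) lets us treat points arbitrarily near the boundary of the polydisc, where the entries of $Y$ may have many zeros.

### 3.2. The case of a smooth fiber

*Proof of Theorem 1.3.* Let $p\nmid B(s)Q(s)$, and choose a place of $\overline k$ above $p$. The completed strict local ring of $\mathcal S$ at the reduction of $s$ is $W[[x_1,\dots,x_n]]$, so we are in case (i). It suffices to show that the coordinates of $s$ lie in $W$. We may assume that $s\ne0$.

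Consider the series
$$\psi(x)=Y^{-1}e(x)\omega(x)=e_0Y^{-1}\omega(x)=\sum_{m\in\mathbb N^n}\psi_m\frac{x^m}{m!},\qquad\psi_m=e_0(\nabla^m\omega)(0)\in\mathcal V_0 .$$
By Lemma 3.2(b), we have $\psi(0)\in p\mathcal V_0$. Modulo $p$, the coefficient of $x_i$ lies in $F^2$ and has the same image in $\operatorname{gr}^2$ as $\nabla_{\partial/\partial x_i}\omega$. The Kodaira-Spencer map is injective modulo $p$, so these $n$ coefficients are linearly independent modulo $p$.

Let $y,y'$ be points with $v(y),v(y')\ge\rho>1/(p-1)$. For $|m|\ge2$ we have $v(m!)\le(|m|-1)/(p-1)$, and hence
$$v\Bigl(\frac{y^m-y'^m}{m!}\Bigr)\ge v(y-y')+(|m|-1)\Bigl(\rho-\frac1{p-1}\Bigr).$$
The linear terms therefore dominate, and
$$v\bigl(\psi(y)-\psi(y')\bigr)=v(y-y').\tag{3.1}$$
Taylor's formula also shows that $Y(y)^{-1}$ is integral.

Suppose that $v(s)<1$. Choose $\rho<1$ with $\rho\ge v(s)$ and $\rho>1/(p-1)$. Lemma 3.2(c) gives a point $y$ with $v(y)=\rho$ and $\psi(y)\equiv0\equiv\psi(0)\pmod p$. This contradicts (3.1).

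Thus $v(s)\ge1$. We have $\psi(s)=0$, and $\psi$ has coefficients in $W[1/p]$. So every conjugate of $s$ over $W[1/p]$ is also a zero of $\psi$. By (3.1), every such conjugate equals $s$. ∎

### 3.3. The case of a singular fiber

**Proposition 3.3.** *In the setting of Theorem 1.1, there is an integer $B_1>0$ such that $B(s)$ divides $B_1Q(s)$ for every attractor point $s$ in the image of $C$.*

*Proof.* Passing to a finite cover of $C$ preserves the hypotheses. We may thus assume that the pullback of $X$ has a projective semistable model near each point of $\overline C\setminus C$ [KKMS73]. Its logarithmic de Rham cohomology is Deligne's canonical extension, and the action of $\Gamma$ extends to it.

We define all these data, and the map $C\to S$, over a number field $k'$, and spread them out away from finitely many primes. Below, "large" depends only on these data. It suffices to show that a point of $C$ mapping to an attractor point cannot reduce to a boundary point $b$ at a large prime $p\nmid Q$.

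Suppose that it does. Fix in advance a local parameter $x$ at $b$ and a local basis of $\mathcal V$ containing $\omega$, both over $k'$. We are then in case (ii); write $s\neq0$ for the coordinate of our point. From now on $N$ denotes the residue on $\mathcal V_0$. It is nonzero, since the local monodromy is infinite.

*First suppose that $N\omega(0)\ne0$.* This vector lies in $F^2$ by Griffiths transversality. It does not lie in the line $F^3$, since $N$ is nilpotent. For large $p$, the induced map $\operatorname{gr}^3\to\operatorname{gr}^2$ is thus nonzero modulo $p$. But it commutes with $e_0$, which acts by $0$ on the source and by $1$ on the target. This is a contradiction.

*Now suppose that $N\omega(0)=0$.* Let $I^{i,j}$ be the Deligne splitting of the limit mixed Hodge structure. The line $F^3$ equals $I^{3,j}$ for one value of $j$, and $N^j$ is injective on it. Hence $j=0$. By conjugation and duality, all pieces other than $I^{3,0}$ and $I^{0,3}$ have $i,j\in\{1,2\}$. Since $N$ has type $(-1,-1)$, its image lies in $I^{1,1}$. Thus $N^2=0$, and $\operatorname{im}N$ lies in $F^1$ and injects into $\operatorname{gr}^1$.

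Let $I\subset\mathcal V_0$ be the saturation of $\operatorname{im}N$. It is stable under $e_0$. For large $p$, the map $I\to\operatorname{gr}^1$ is injective modulo $p$. By Lemma 3.2(b), the idempotent $1-e_0$ vanishes on $I/pI$, and therefore on $I$. It follows that $N=e_0N=Ne_0$. Putting $\mathcal N(x)=YNY^{-1}$, we obtain
$$z(x):=\mathcal N(x)\omega(x)=\mathcal N(x)e(x)\omega(x).\tag{3.2}$$

The series $z$ has coefficients in $k'$ and is independent of $p$ and $s$. It is not identically zero. Otherwise the complex period vector of $\omega$ would lie in the kernel of the logarithm of local monodromy. Its analytic continuations would then span a proper subspace stable under monodromy, contrary to full monodromy.

Let $m\ge1$ be the order of vanishing of $z$. We may assume that $p>12m$ and that the leading coefficient of $z$ is nonzero modulo $p$.

Write $\nabla_{x\,d/dx}=x\frac d{dx}+\sum_{i\ge0}\Theta_ix^i$, with $\Theta_i$ integral and $\Theta_0=N$. The coefficients of the horizontal endomorphism $\mathcal N$ satisfy
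$$(j+\operatorname{ad}N)\mathcal N_j=-\sum_{i=1}^j[\Theta_i,\mathcal N_{j-i}].$$
Since $(\operatorname{ad}N)^3=0$, induction gives $v(\mathcal N_j)\ge-3v(j!)$. The same bound holds for the coefficients of $z$.

Let $y$ be a point with $v(y)=\rho\ge1/(2m)$. In both series the coefficients of degree $j<p$ are integral. A term of degree $j\ge p$, evaluated at $y$, has valuation at least
$$j\Bigl(\rho-\frac3{p-1}\Bigr)\ge\frac{j\rho}2>m\rho.$$
Consequently
$$\mathcal N(y)\ \text{is integral},\qquad v(z(y))=m\,v(y).\tag{3.3}$$

If $v(s)\ge1/(2m)$, then (3.3) gives $z(s)\ne0$. This contradicts (3.2) and Lemma 3.2(a). Otherwise, apply Lemma 3.2(c) with $\rho=1/(2m)$. At the resulting point, (3.2) gives $v(z(y))\ge1$, while (3.3) gives $v(z(y))=1/2$. This is again a contradiction. ∎

## 4. Frobenius elements of small norm

### 4.1. An effective Chebotarev bound

The following theorem extends to all number fields the zero-free half-plane for Dirichlet $L$-functions of [OAI26a].

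**Theorem 4.1** (Liu [Liu26, Theorem 17.1]). *There is a constant $\beta<1$ such that no Dedekind zeta function has a zero with real part greater than $\beta$.*

We may assume that $\beta\ge1/2$. The argument of Lagarias and Odlyzko [LO77] then gives the following.

**Lemma 4.2.** *Let $L/K$ be a Galois extension of number fields of degree at most $m$, and put $\nu=[L:\mathbb Q]$. Let $P\ge3$ be an integer divisible by every prime ramified in $L/\mathbb Q$. Every conjugacy class of $\operatorname{Gal}(L/K)$ is the Frobenius class of a prime of $K$ whose norm is a rational prime $p$ with*
$$p\nmid P,\qquad p\le c\,(\nu\log P)^c,$$
*where $c$ depends only on $m$.*

*Proof.* Hensel's bound for the different gives
$$\log|d_L|\le\nu\sum_{p\mid P}(\log p+\log\nu)\ll\nu^2\log P.$$
Take $\gamma$ in the given class and let $E$ be its fixed field. The function $\zeta_L$ is the product of the Hecke $L$-functions of $E$ attached to the characters $\chi$ of $\langle\gamma\rangle$. These are holomorphic away from $1$ and do not vanish at $1$. So none has a zero with real part greater than $\beta$.

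Put $\beta'=(1+\beta)/2$. The standard partial fraction expansion and zero count [LO77, §5] give
$$\frac{L'}{L}(\beta'+it,\chi)\ll\log|d_L|+\nu\log(|t|+2).$$
Let $\Lambda_E$ be the von Mangoldt function of $E$. Mellin inversion and a shift of contour to the line $\beta'$ give, for $U\ge2$,
$$\sum_{\mathfrak a}\Lambda_E(\mathfrak a)\chi(\mathfrak a)e^{-N\mathfrak a/U}=\delta_{\chi=1}U+O\bigl(U^{\beta'}\nu^2\log P\bigr).$$

Ideals whose norm is not prime contribute $O(\nu U^{1/2})$. Those whose norm is a prime dividing $P$ contribute $O(\nu\log P)$, and those of norm greater than $U^2$ contribute $O(\nu)$.

Now average against $\overline\chi(\gamma)$. The main term is at least $U/m$, and it exceeds all the errors for a suitable $U\ll_m(\nu^2\log P)^{1/(1-\beta')}$. We obtain a prime of $E$ with Frobenius element $\gamma$ and prime norm $p\le U^2$, where $p\nmid P$. The prime of $K$ below it has the required properties. ∎

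### 4.2. Large Galois orbits

**Proposition 4.3.** *There is a constant $c$ such that every attractor point $s$ satisfies*
$$Q(s)\le c\,\bigl([k(s):k]\cdot\log(B(s)Q(s))\bigr)^c.$$

*Proof.* Write $Q$, $B$, $a$ for $Q(s)$, $B(s)$, $a_s$, and put $b=2h+2$. Let $K/K_s$ be the extension cut out by $V_{\mathbb Z}/3V_{\mathbb Z}$. Let $\rho_\ell$ be the representation of $\operatorname{Gal}(\overline k/K)$ on $V_\ell$, and let $G_\ell$ be the Zariski closure of its image.

For a prime $\mathfrak p\nmid B\ell$ of $K$, the geometric Frobenius has a characteristic polynomial $P_{\mathfrak p}\in\mathbb Z[T]$. It is independent of $\ell$, and its roots have absolute value $N\mathfrak p^{3/2}$ [Del74, KM74].

We first describe, independently of $\ell$, Frobenius elements which separate the eigenspaces of $a$. The argument follows Serre's theory of Frobenius tori. The roots of $P_{\mathfrak p}$ are $3$-adically congruent to $1$ modulo $3$, so they generate a torsion-free group. Each Frobenius element therefore lies in the identity component of $G_\ell$. By the Chebotarev theorem, $G_\ell$ is connected.

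Let $r$ be the number of distinct weights on $V_\ell$ of a maximal torus of $G_\ell$. Every element of $G_\ell$ has at most $r$ distinct eigenvalues, with equality on a dense open set. Thus $r$ is the largest number of distinct roots attained by infinitely many $P_{\mathfrak p}$. In particular it is independent of $\ell$.

Let $V^\pm\subset V_\ell\otimes\mathbb C_\ell$ be the eigenspaces of $a$. They are stable under $G_\ell$. The Hodge-Tate cocharacter takes values in $G_{\ell,\mathbb C_\ell}$ [Ser79]. By Lemma 2.1(c), it has no weight in common on $V^+$ and $V^-$. The same is then true of every maximal torus. We conclude:

(∗) If $P_{\mathfrak p}$ has $r$ distinct roots, then for every $\ell$ prime to $\mathfrak p$, the Frobenius at $\mathfrak p$ has no eigenvalue in common on $V^+$ and $V^-$.

Next we find such a prime of small norm, using Faltings's device [Fal83, §5] to work in an extension of bounded degree. The function
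$$\Delta(g)=\det\bigl(\operatorname{tr}g^{i+j}\bigr)_{0\le i,j<r}$$
is nonzero at $g\in G_3$ exactly when $g$ has $r$ distinct eigenvalues. It is a homogeneous polynomial of degree $r(r-1)$ in the entries of $g$.

Let $\mathcal A$ be the $\mathbb Z_3$-algebra spanned by the elements $\rho_3(\sigma)^{\otimes r(r-1)}$. Its rank is bounded in terms of $b$, and $\Delta$ defines a nonzero linear form on it. Rescale this form so that it maps $\mathcal A$ onto $\mathbb Z_3$. Its reduction modulo $3$ is then a nonzero class function on the image of $\operatorname{Gal}(\overline k/K)$ in $(\mathcal A/3\mathcal A)^\times$.

Let $L/K$ be the extension cut out by this image. Its degree is bounded in terms of $b$, and $[L:\mathbb Q]\ll[k(s):k]$. The extension $L/K_s$ is unramified outside $B$. By Theorem 1.3, the extension $L/\mathbb Q$ is unramified outside $BQ$. Lemma 4.2 now gives a prime $\mathfrak p$ of norm $p\nmid BQ$ such that $P_{\mathfrak p}$ has $r$ distinct roots and
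$$p\le c\,\bigl([k(s):k]\log(BQ)\bigr)^c.\tag{4.1}$$

Let $\alpha_1,\dots,\alpha_b$ be the roots of $P_{\mathfrak p}$, with multiplicity, and put
$$D=\prod_{(i,j):\ \alpha_i\ne\alpha_j}(\alpha_i-\alpha_j).$$
This is a nonzero integer with $|D|\le(2p^{3/2})^{b^2}$. We claim that $Q$ divides $D$.

Let $\ell\mid Q$, so that $\ell\ne p$. Let $\mathcal R$ be the resultant of the characteristic polynomials of Frobenius on $V^+$ and $V^-$. By (∗), $\mathcal R^2$ divides $D$ in $\overline{\mathbb Z}_\ell$.

By Bézout's identity, $\mathcal R$ times the projector onto either eigenspace is a polynomial in Frobenius with coefficients in $\overline{\mathbb Z}_\ell$. Hence $\mathcal Ra/\sqrt Q$ preserves $V_{\mathbb Z}\otimes\overline{\mathbb Z}_\ell$. Since $a$ is primitive, $\sqrt Q$ divides $\mathcal R$. This proves the claim, and the proposition follows from (4.1). ∎

## 5. Counting attractor points

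### 5.1. Points with bounded $Q$

Let $\mathrm{HL}_{\rm pos}\subset S(\mathbb C)$ be the union of the special subvarieties of positive dimension whose generic Mumford-Tate group is smaller than $\mathrm{GSp}_{2h+2}$. By (H2), these have positive period dimension. Our variation has level 3 and simple adjoint group. So $\mathrm{HL}_{\rm pos}$ is a proper closed algebraic subset, by [BKU24, Theorem 1.5].

It contains every proper weakly special subvariety of positive dimension. Indeed, the connected monodromy group of such a subvariety is a nontrivial proper subgroup of $\mathrm{Sp}_{2h+2}$, and it is normal in the generic Mumford-Tate group [And92].

**Proposition 5.1.** *For every $\eta>0$, the number of attractor points $s\notin\mathrm{HL}_{\rm pos}$ with $Q(s)\le T$ is $O_\eta(T^\eta)$.*

*Proof.* By [BKT20, Theorem 1.5 and §4], we can cover $S(\mathbb C)$ by finitely many simply connected open sets $U$ with two properties. After trivializing the lattice on $U$, the period map is definable in $\mathbb R_{\rm an,exp}$. Moreover, the Hodge metrics at points of $U$ lie in finitely many Siegel sets. It suffices to treat one such $U$.

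The map $z\mapsto\epsilon_z\in\operatorname{End}(V_{\mathbb R})$ is definable on $U$. We claim that its fibers are finite. Let $\Pi$ be the $+1$-eigenspace of $\epsilon_z$. A tangent vector at $z$ to the analytic set $\{F^3\subset\Pi\}$ moves $F^3$ within $F^2\cap\Pi=F^3$. It is therefore zero by (H2). So the fibers are discrete, and by definability they have bounded cardinality.

At an attractor point, the integral matrix $a_s$ is a similitude of the Hodge metric. It thus lies in $\mathfrak S\mathfrak S^{-1}$ for one of finitely many Siegel sets $\mathfrak S\subset\mathrm{GL}(V_{\mathbb R})$. By [Orr18, Theorem 1.1], an integral matrix in $\mathfrak S\mathfrak S^{-1}$ has entries bounded by a constant times the absolute value of its determinant. Here $|\det a_s|=Q(s)^{h+1}$. So the entries of $\epsilon_s$ are algebraic numbers of degree at most 2 and of height polynomial in $T$.

The Pila-Wilkie theorem for points of bounded degree [Pil09, Theorem 1.6] now gives the result, provided that the definable set
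$$\{\epsilon_z:z\in U\setminus\mathrm{HL}_{\rm pos}\}$$
contains no semialgebraic arc. Suppose that it contains one. After shrinking, the arc lifts to a nonconstant continuous arc in $U\setminus\mathrm{HL}_{\rm pos}$.

The $+1$-eigenspaces along the arc are lines in $\mathbb P(V_{\mathbb C})=\mathbb P^{2h+1}$. They belong to a one-dimensional algebraic family, so they lie in an algebraic set $\Sigma$ of dimension at most 2. In the compact dual $\check D$ of the period domain, the condition $[F^3]\in\Sigma$ defines an algebraic set $\check\Sigma$ of codimension at least $2h-1$.

The graph of the period map meets $S\times\check\Sigma$ along our lifted arc. So the intersection has a component of positive dimension meeting that arc. Its codimension in the graph is at most $n-1$. Since $n\le h$ by (H2), we have $n-1<2h-1$.

The Ax-Schanuel theorem [BT19, Theorem 1.1] says that a component of smaller than expected codimension projects into a proper weakly special subvariety of $S$. Our arc therefore meets $\mathrm{HL}_{\rm pos}$, a contradiction. ∎

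### 5.2. Proofs of the finiteness theorems

Let $Z$ be the smallest closed $k$-subvariety of $S$ containing $\mathrm{HL}_{\rm pos}\cap S(\overline k)$. It is a finite union of Galois conjugates of subvarieties of $\mathrm{HL}_{\rm pos}$, so $Z\ne S$.

*Proof of Theorem 1.2.* Let $s\notin Z$ be an attractor point. By Lemma 2.1(a), all its conjugates over $k$ are counted in Proposition 5.1 with $T=Q(s)$. Hence $[k(s):k]\ll_\eta Q(s)^\eta$.

Insert this in Proposition 4.3, with $\eta=1/(4c)$, and absorb the powers of $\log Q(s)$. We obtain
$$Q(s)^{1/2}\ll(\log B(s))^c.$$
This is the first assertion. The second follows by applying Proposition 5.1 once more. ∎

*Proof of Theorem 1.1.* The image of $C$ is not contained in $Z$. Otherwise some Galois conjugate of $C$ would map into $\mathrm{HL}_{\rm pos}$, and so would not have full monodromy. But full monodromy can be read from the geometric $\ell$-adic monodromy group, which conjugation preserves. Thus only finitely many points of $C$ map to $Z$.

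For an attractor point $s\notin Z$ in the image of $C$, Theorem 1.2 and Proposition 3.3 give
$$Q(s)\le c\,\bigl(\log(B_1Q(s))\bigr)^c.$$
So $Q(s)$ is bounded, and Proposition 5.1 leaves finitely many possibilities for $s$. The map $C\to S$ is nonconstant, so its fibers are finite. ∎

## 6. Quintic threefolds

**Example 6.1 (All smooth quintics).** After inverting finitely many primes, the moduli stack of smooth quintic threefolds has a finite étale cover by a smooth affine scheme [JL17]. Let $S$ be a geometric component of its generic fiber, and let $\Gamma$ be trivial. Condition (H1) holds with $h=101$, and (H2) holds because the canonical bundle is trivial. Condition (H3) follows from [Del74, Théorème 5.10].

Theorem 1.2 therefore gives a proper closed subset of the moduli space with the following property. For each positive integer $m$, only finitely many $\overline{\mathbb Q}$-isomorphism classes of quintics outside this subset are attractors and have potentially smooth quintic reduction at all places not dividing $m$.

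**Example 6.2 (Lefschetz pencils).** Take any Lefschetz pencil of quintic threefolds over $\overline{\mathbb Q}$. It has full monodromy by the same theorem of Deligne, and its local monodromies are nontrivial transvections. A finite cover of its smooth locus maps to the variety $S$ of Example 6.1. By Theorem 1.1, only finitely many members of the pencil are attractors, with no condition on their reduction.

**Example 6.3 (The Dwork pencil).** Consider
$$x_0^5+x_1^5+x_2^5+x_3^5+x_4^5=t\,x_0x_1x_2x_3x_4$$
over $S=\mathbb A^1\setminus\{t^5=5^5\}$. Take $k=\mathbb Q(\zeta_5)$ and $\Gamma=\{(\zeta_i)\in\mu_5^5:\prod\zeta_i=1\}$, so that $h=1$.

The monomial $x_0x_1x_2x_3x_4$ spans the invariant part of the Jacobian ring in degree 5, which gives (H2). The monodromy is Zariski dense in $\mathrm{Sp}_4$. It is a transvection at each finite singular point and is maximally unipotent at infinity [HSBT10, §1].

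Theorem 1.1 applies with $C=S$. By Remark 2.2, only finitely many $t\in\overline{\mathbb Q}$ give a Sato-Tate group that lies in a conjugate of $\mathrm{SU}(2)\times\mathrm{SU}(2)$ over some number field. The same conclusion holds for every family with Hodge numbers $(1,1,1,1)$ satisfying the hypotheses of Theorem 1.1.
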